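\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\hh}{\mathfrak h}\newcommand{\HH}{\mathfrak H}
\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\bT}{\mathbf T}

\begin{document}
\title{Extended states for the random displacement model}
\author{Claude}
\date{Autonomous unpublished manuscript}
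\maketitle

\centerline{\bf Abstract}
\medskip
{\sl We show that the three-dimensional random displacement model has absolutely continuous spectrum at small coupling. Combined with the localization theorem of Klopp, Loss, Nakamura and Stolz, this gives a continuum operator with both a localized and a delocalized energy region. The distribution of the displacements is arbitrary, and the proof applies to all bounded i.i.d.\ potentials in the unit cells of $\R^3$. It uses neither monotonicity nor a Wegner estimate.}

\section{Introduction}

The subject of this paper is the {\it random displacement model} (RDM)
\begin{equation}\label{rdm}
H=-\Delta+\lambda\sum_{a\in\Z^3}q(x-a-\omega_a)\qquad\text{in }L^2(\R^3),
\end{equation}
with i.i.d.\ displacements $\omega_a$. Klopp, Loss, Nakamura and Stolz \cite{KLNS} proved that it is localized at the bottom of its spectrum. They pointed out that the other half of the physical picture, extended states at higher energies, was open. We supply this half for small $\lambda$. In the simplest setting of \cite{KLNS} the outcome is as follows.

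\begin{theorem}\label{thm:special}
Let $0\ne q\in C_0^\infty(\R^3)$ be radial, of one sign, and supported in $\{|x|\le r\}$ with $r<1/4$. Let the $\omega_a$ be uniformly distributed on $[r-\frac12,\frac12-r]^3$. For each sufficiently small $\lambda>0$, almost surely:

(a) near the bottom of the spectrum, $H$ has pure point spectrum with exponentially decaying eigenfunctions;

(b) $H$ has absolutely continuous spectrum. Its essential support contains $(0,\pi^2)$ up to a set whose measure tends to zero with $\lambda$.
\end{theorem}

Part (a) is Theorem 1.1 of \cite{KLNS}. Part (b) is new.

For a long time extended states of ergodic random operators were known only on trees and similar graphs, starting with \cite{Klein}. In Euclidean space there were diffusion results on long but finite time scales \cite{ESY,BDH}. Recently the preprint \cite{OA1} obtained an interval of purely absolutely continuous spectrum for the Anderson model on $\Z^d$, $d\ge3$, with weak, uniformly distributed disorder. Yang and Yin \cite{YY} explain that method and use it in finite volume. Their introduction also reports further lattice results for Gaussian and Bernoulli disorder. We know of no corresponding result in the literature for continuum models.

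Our overall plan is taken from \cite{OA1}. Randomness which has not yet been revealed is replaced by a self-consistent damping. From scale to scale one carries fourth moments of resolvent rows, the entrywise square of the resolvent, and a Dirichlet form coming from Ward's identity. Unfavorable samples are replaced by auxiliary ones and restored later, and a rank argument concludes. A hierarchy of increasingly sparse ``ports'' appears in \cite{OA2}. No theorem from these preprints is used below.

The proof in \cite{OA1} relies on perturbations of rank one, on the binary digits of a uniform variable, and on spectral averaging. The RDM offers no linear random parameter to which these apply. The most serious problem is that moving a scatterer is a perturbation of infinite rank. The corresponding damping is a compact operator, so there are {\it dark} waves which it barely absorbs. Hence the damping alone neither bounds the resolvent nor makes it decay.

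We treat the more general operator
\begin{equation}\label{model}
H=-\Delta+\lambda\sum_{a\in\Z^3}v_a(x-a),
\end{equation}
where the $v_a$ are i.i.d.\ real random functions which are supported in $\Lambda_1=[-\frac12,\frac12]^3$, uniformly bounded, and not deterministic. Put $\bar v=\E v_0$, $\mathring v=v_0-\bar v$ and
\[
\mathsf s(\xi)=\E\Big|\int\mathring v(x)e^{-i\xi\cdot x}dx\Big|^2 .
\]
Let $\mathcal F$ be the set of $E\in(0,\pi^2)$ such that $\mathsf s$ vanishes on some sphere of radius $\sqrt E$ passing through the origin. This set is finite. Otherwise the real analytic function $\mathsf s\not\equiv0$ would have an accumulation point of zeros on almost every line through the origin.

\begin{theorem}\label{thm:main}
Let $I\subset(0,\pi^2)\setminus\mathcal F$ be compact and $n\ge1$. For all sufficiently small $\lambda>0$ there is a non-random Borel set $I_\lambda\subset I$ with $|I\setminus I_\lambda|\le\lambda^n$ which is almost surely contained in an essential support of the absolutely continuous spectrum of \eqref{model}.
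\end{theorem}

This contains Theorem~\ref{thm:special}(b). It also covers Bernoulli displacements, single-site potentials without sign or symmetry, and non-overlapping alloy-type models with any bounded non-constant couplings. The restriction $E<\pi^2$ excludes Bragg resonances.

Section~\ref{sec:media} sets up the induction. A sparse set of cells is left entirely unrevealed and carries the operator-valued coherent potential of \cite{Soven}. This is why no regularity of the distribution is needed. Section~\ref{sec:init} starts the induction. Sections~\ref{sec:det} and~\ref{sec:close} contain the deterministic and the probabilistic half of one step. Dark waves are controlled by the inequality (G4) below, and decay is obtained by revealing cells in radial order.

Section~\ref{sec:step} completes the step and shows how the true potential is restored. It turns out that a wave emitted by a defect either spreads or is extremely weak. A resonance of the second kind is excluded by averaging over the energy. Section~\ref{sec:ac} derives Theorem~\ref{thm:main}, and Section~\ref{sec:concl} lists what remains open.

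\section{Ports and effective media}\label{sec:media}

\subsection{Scales and notation}
Fix $E=\kappa^2\in I$. Constants $C,c>0$ depend only on $I$ and the law of $v_0$, and a $C$ in an exponent is absolute. We choose, in this order, a large absolute integer $M$, a number $p\ge200M^2+n$, a small $\delta>0$, and a small $\lambda$. We put $J=10M^2$.

Let $\ell_0$ be the least power of $2$ above $\lambda^{-2}$, $s_0=1$ and $R_0=\ell_0\log\ell_0$. Let $K_k$ be the least power of $64$ above $\ell_k^\delta$, and
\[
s_{k+1}=K_k^{1/3}s_k,\qquad\ell_{k+1}=K_k^{1/2}\ell_k,\qquad R_{k+1}=K_k^{1/2}R_k\log^{11}\ell_k .
\]
Then $\ell_k=\ell_0s_k^{3/2}$ and $N_k:=(\ell_k/s_k)^3=\ell_0^2\ell_k$. Here $s_k$ is the spacing of the unrevealed cells and $\ell_k$ is the diffusion length. At a fixed level we drop the index $k$ and denote level $k+1$ by a prime. We set $\bar R=R\log^2\ell$ and $\varrho=R'/\log\ell$.

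We write $X\prec Y$ if $X\le C_\varepsilon\ell^\varepsilon Y$ for every $\varepsilon>0$, uniformly in $k$ and $\lambda$. Since $\log\ell_k$ grows geometrically, $R\prec\ell$. A quantity is {\it negligible} if it is $O(\ell^{-m})$ for every $m$. An event has {\it high probability} if its complement has negligible probability.

We identify $L^2(\R^3)$ with $\ell^2(\Z^3;\hh)$, $\hh=L^2(\Lambda_1)$, and use the maximum distance on $\Z^3$. For an operator, $\|X\|$ is the operator norm, $|X|$ the Hilbert--Schmidt norm, $|X|_*=|X|+|\tr X|$, and $X^T$ the transpose. The norm
\[
[X]_b=\sup_x\sum_ye^{|x-y|/b}\big(|X_{xy}|+|X_{yx}|\big)
\]
is submultiplicative. We say that $X$ has {\it range} $b$ if its part with $|x-y|>b$ is negligible in this norm.

\subsection{Tuned media}
A {\it medium} consists of a set $A\subset\Z^3$ of {\it ports}, an operator $\Sigma_a=\Sigma_a^T$ on $\hh$ at each port, and a real potential $\hat V_x$ in every other cell, all of norm $O(\lambda)$. We require that
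\[
G=(\hat H-E)^{-1},\qquad\hat H=-\Delta+\sum_{x\notin A}\hat V_x+\sum_{a\in A}\Sigma_a,
\]
is bounded. Let $g_a=G_{aa}$, and let $F=F^T$ be the off-diagonal part of $1_AG1_A$. Put
\[
\Gamma_a=\lambda^2\gamma_a=-\im\Sigma_a,\qquad U_a=\lambda v_a-\Sigma_a,\qquad T_a=U_a(1+g_aU_a)^{-1}.
\]
The $g_a$ will always be bounded, so $\|T_a\|\le C\lambda$. The medium is {\it tuned} if $\E T_a=0$ for all $a$, where only $v_a$ is averaged.

Let $\HH$ be the real Hilbert space of operators $X+t1$ on $\hh$, with $X$ self-adjoint and Hilbert--Schmidt and $t\in\R$. For fields $X:A\to\HH$ define
\[
(\cL X)_a=\lambda^2\sum_bF_{ba}^*X_bF_{ba},\qquad\cS_aX=\lambda^{-2}\,\E\,T_a^*XT_a,\qquad\cP=\cS\cL,\qquad\rho=\cL\gamma .
\]
The {\it transfer operator} $\cP$ preserves the operator order. We define $\cQ$, on fields of complex Hilbert--Schmidt operators, in the same way as $\cP$, with transposes in place of adjoints. We write $\|X\|_1,\|X\|_2,\|X\|_\infty$ for the usual norms of fields. On fields $Y$ of linear functionals our operators act from the right. A trace class $Y\ge0$ defines the functional $X\mapsto\tr YX$, whose norm is comparable to $\tr Y$.

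\begin{lemma}\label{lem:ward}
In a tuned medium $\rho_a=\im g_a-g_a^*\Gamma_ag_a$, and
\[
\cP\gamma=\cS\rho=\gamma,\qquad\sum_a\tr\rho_a^T\cP_{ab}X=\tr\rho_b^TX .
\]
The numbers $\tr\rho_a^T\cP_{ab}\gamma_b=\lambda^2\tr\gamma_aF_{ba}^*\gamma_bF_{ba}$ are symmetric in $a,b$.
\end{lemma}

\begin{proof}
The first claim is Ward's identity $\im G=G^*\Gamma G$. From $T=U(1-gT)$ and $\im U=\Gamma$ we get
\begin{equation}\label{optical}
\im T+T^*(\im g)T=(1-gT)^*\Gamma(1-gT).
\end{equation}
Averaging gives $\cS\rho=\gamma$. The transposed identities are $\E T_a\rho_a^TT_a^*=\Gamma_a$ and $\rho_b^T=\sum_aF_{ba}\Gamma_aF_{ba}^*$. They give the remaining claims.
\end{proof}

\subsection{The kinetic limit}
For $\theta\in\mathbb S^2$ let $e_\theta=e^{i\kappa\theta\cdot x}\in\hh$, let $P_\theta$ be the projection onto $e_\theta$, and let $d\mu=\kappa\,d\theta/16\pi^2$. Let $g^0$ be the diagonal block of $(-\Delta-E-i0)^{-1}$. Put
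\[
\rho^0=\im g^0=\int P_\theta\,d\mu,\qquad\cS^0X=\E\,\mathring vX\mathring v,\qquad\gamma^0=\cS^0\rho^0 .
\]
As $E\notin\mathcal F$, we have $\sigma(\theta):=\langle e_\theta,\gamma^0e_\theta\rangle=\int\mathsf s(\kappa\theta-\kappa\theta')\,d\mu(\theta')\ge c$. Let $\tau(X)=\tr\rho^0X/\tr\rho^0\gamma^0$ and $X^\perp=X-\tau(X)\gamma^0$. For $\zeta\in\R^3$ let
\begin{equation}\label{boltz}
\cP^0(\zeta)X=\cS^0\int\frac{\langle e_\theta,Xe_\theta\rangle}{\sigma(\theta)-i\kappa\theta\cdot\zeta}\,P_\theta\,d\mu .
\end{equation}

\begin{lemma}\label{lem:boltz}
There is an equivalent scalar product on $\HH$ such that $(\gamma^0,X)=\tau(X)$ and, on the complexification,
\[
\operatorname{Re}(X,(1-\cP^0(\zeta))X)\ge c\big(\|X^\perp\|_\HH^2+\min(1,|\zeta|^2)|\tau(X)|^2\big).
\]
\end{lemma}

\begin{proof}
Give $\mathbb S^2$ the probability measure proportional to $\sigma\,d\mu$. Then $\cP^0=\mathcal Jm\mathcal I$, where
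\[
\mathcal IX=\frac{\langle e_\theta,Xe_\theta\rangle}{\sigma},\qquad m=\frac{\sigma}{\sigma-i\kappa\theta\cdot\zeta},\qquad\mathcal Jy=\cS^0\int yP_\theta\,d\mu .
\]
The operator $\mathcal{IJ}$ is a compact self-adjoint Markov operator. Its kernel is positive almost everywhere by analyticity, so its norm on $1^\perp$ is less than one. Define $\|X\|_\HH^2=\|\mathcal IX\|^2+\varepsilon\|X^\perp\|_{\rm old}^2$. For small $\varepsilon$ both $\mathcal I$ and $\mathcal J$ are contractions. Twice the real part in question is at least
\[
\|X\|_\HH^2-\|\cP^0X\|_\HH^2\ge\varepsilon\|X^\perp\|_{\rm old}^2+\int(1-|m|^2)\,|\tau(X)+\mathcal IX^\perp|^2 .
\]
Finally, $\int(1-|m|^2)\ge c\min(1,|\zeta|^2)$.
\end{proof}

We use this scalar product from now on. To make the conserved quantities of Lemma~\ref{lem:ward} independent of the site, put
\[
\mathcal A_aX=X+\tau(X)(\gamma_a-\gamma^0),\qquad\mathcal B_aX=X+\frac{\tr(\rho_a^T-\rho^0)X}{\tr\rho^0\gamma^0}\gamma^0,
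\]
and $\cD=\mathcal B(1-\cP)\mathcal A$. Then $(\gamma^0,\cD_{ab}\gamma^0)$ is symmetric in $a,b$, and
\begin{equation}\label{sumzero}
\sum_b\cD_{ab}\gamma^0=0,\qquad\sum_a(\gamma^0,\cD_{ab}X)=0 .
\end{equation}
We compare $\cD$ with the energy
\[
\cE_A(X)=\inf_{f\in\ell^2(\Z^3)}\Big\{\sum_{a\in A}\|X_a-f(a)\gamma^0\|_\HH^2+\ell_0^2\|\nabla f\|^2\Big\}.
\]

\subsection{The induction hypothesis}
Let $\epsilon_k=\epsilon_0+\sum_{j<k}K_j^{-1/8}$, where $\epsilon_0\to0$ as $\lambda\to0$. This number and the constants $\beta$, $c_0$ and $C_0\ge\beta\tr\rho^0+2$ are provided by Section~\ref{sec:init}. Put $\beta_k=\beta+\epsilon_k$. A tuned medium is {\it good at level $k$} if the following hold.

\begin{itemize}
\item[(G1)] Each dyadic $s$-cube contains at most one port, and each dyadic $\ell$-cube at least $(1-\epsilon_k)N$. For $j<k$, no port lies in a dyadic $s_j$-cube touching the boundary of its $s_{j+6}$-cube.
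\item[(G2)] $|g_a-g^0|+|\rho_a-\rho^0|_*+|\lambda^{-2}(\Sigma_a-\lambda\bar v)+\cS^0g^0|\le\epsilon_k$.
\item[(G3)] $|F_{ab}|\le K|a-b|^{-1/4}$, \ $\lambda^2\sum_b|F_{ab}|^4\le\ell^{-3/5}$, \ $\lambda^2\|F\|\le K^2$.
\item[(G4)] $\cL1\le\beta_k\rho+K^{-9/10}$ and $\tr(\cL1)_a\le C_0$.
\item[(G5)] $\|\cQ\|\le\frac12$ and $\|Y\cP\|_2\le K^{-1/4}\|Y\|_2+K^{1/3}N^{-1/2}\|Y\|_1$.
\item[(G6)] $(X,\cD X)\ge(c_0-\epsilon_k)\cE_A(X)$ for $X\in\ell^2$.
\item[(G7)] $[G1_A]_R\le\Theta$ and $[G]_R\le\Theta^2$, where $\Theta\le\ell^{C_1/\delta}$ with $C_1$ absolute.
\end{itemize}

We note some consequences. By (G7), $G$ has range $\bar R$. By (G4) and $\|\cP_{ab}\|+\|\cQ_{ab}\|\le C\lambda^2|F_{ab}|^2$, the operators $\cP$ and $\cQ$ are bounded on $\ell^1$, $\ell^2$ and $\ell^\infty$. By (G1), ports are $s/K^2$ apart. Hence (G3) gives
\begin{equation}\label{entries}
\begin{gathered}
\lambda^2|F_{ab}|^2\le K^C\ell^{-1/3},\qquad\lambda^2|F_{ab}|^4\le K^C\ell^{-2/3},\\
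\lambda^2\sum_{|b-a|\le\ell^{1/4}}|F_{ab}|^2\le K^C\ell^{-1/4}.
\end{gathered}
\end{equation}
From (G4) and $\cP\gamma=\gamma$ we get
\begin{equation}\label{bright}
\cP1\le\beta_k\gamma+CK^{-9/10},\qquad\cP^m1\le2\beta\gamma+(CK^{-9/10})^m .
\end{equation}
The second bound uses $\gamma\ge0$, which follows from the first. Indeed, if $\gamma\ge-t$ with $t\ge0$, then $\gamma=\cP\gamma\ge-t\beta_k\gamma-CtK^{-9/10}$, so $\gamma\ge-t/2$.

\section{The initial medium}\label{sec:init}

\begin{proposition}\label{prop:init}
There is a good medium at level $0$ with $A=\Z^3$.
\end{proposition}

\begin{proof}
Take $\Sigma_a=\lambda\bar v+\lambda^2S$, with $S=S^T$ in a small Hilbert--Schmidt ball around $-\cS^0g^0$. Floquet theory gives $G_{ab}=(2\pi)^{-3}\int e^{i\xi\cdot(a-b)}G(\xi)\,d\xi$, with $\xi\in[-\pi,\pi]^3$. As $E<\pi^2$, the only free Floquet eigenvalue which approaches $E$ is $|\xi|^2$, and it is simple there. By analytic perturbation theory,
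\begin{equation}\label{floq}
G(\xi)=\frac{P(\xi)}{u(\xi)-i\lambda^2\tilde\sigma(\xi)}+G^{\rm reg}(\xi).
\end{equation}
Here $P$ is supported in a thin fixed shell around the sphere $|\xi|=\kappa$. Near that sphere it is the projection onto $e^{i\xi\cdot x}$, up to $O(\lambda)$. The real functions $u,\tilde\sigma$ satisfy
\[
u=|\xi|^2-E+O(\lambda),\qquad\tilde\sigma=-\langle e^{i\xi\cdot x},(\im S)e^{i\xi\cdot x}\rangle+O(\lambda)\ge c .
\]
The term $G^{\rm reg}$ is smooth and periodic, and differs from its free value by $O(\lambda)$. All of this holds in Hilbert--Schmidt norm and with derivatives.

Use $(u,\xi/|\xi|)$ as coordinates. Plemelj's formula gives $G_{00}\to g^0$ as $\lambda\to0$, uniformly in $S$. The holomorphic map
\[
S\mapsto S+\lambda^{-2}\E T_0=-\cS^0G_{00}+O(\lambda)
\]
therefore sends our ball into a concentric ball of radius $o(1)$. It is a contraction there by Cauchy's estimate, and its fixed point gives a tuned medium.

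The function $G(\xi)$ continues to $|\im\xi|\le c\lambda^2$. There it is bounded by $C/(|u|+\lambda^2)$ on the shell and by $C$ elsewhere. By Parseval's identity,
\begin{equation}\label{expmom}
\lambda^2\sum_be^{c\lambda^2|a-b|}|G_{ab}|^2\le C .
\end{equation}
This gives (G7) and the trace bound in (G4). Stationary phase on the nearly spherical level surfaces of $u$ gives $|F_{ab}|\le C|a-b|^{-1}\log\ell$. Together with $\|G\|\le C\lambda^{-2}$ this proves (G3). It also proves the second part of (G5), on splitting $\cP$ at the distance $\ell K^{-1/3}$. Since $\sigma\ge c$, \eqref{floq} implies
\[
\|G(\xi)f\|^2\le C\langle G(\xi)f,\gamma G(\xi)f\rangle+C\|f\|^2 .
\]
Integration gives $\cL1\le\beta\rho+C\lambda^2$.

The Fourier symbol of $\cL$ at momentum $\lambda^2\zeta$ is, up to $O(\lambda^2)$,
\[
X\mapsto\lambda^2(2\pi)^{-3}\int G(\xi+\lambda^2\zeta)^*XG(\xi)\,d\xi .
\]
For bounded $\zeta$ substitute $u=\lambda^2t$ and use
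\[
\int\frac{dt}{(t-i\sigma)(t+2\kappa\theta\cdot\zeta+i\sigma)}=\frac{\pi}{\sigma-i\kappa\theta\cdot\zeta}.
\]
The symbol converges in trace norm to the integral in \eqref{boltz}. The case $\zeta=0$ completes (G2). For $\cQ$ both poles lie on the same side, and the limit is zero.

These limits are uniform in $\zeta$. Indeed, $\lambda G(\xi)$ is concentrated in $L^2$ on a layer $|u|=O(\lambda^2)$. If $|\zeta|\to\infty$, this layer and its translate overlap in measure $o(\lambda^2)$. So both symbols tend to zero, as does \eqref{boltz}. In particular $\|\cQ\|\to0$.

Thus the symbol of $\cD$ converges uniformly to $1-\cP^0(\zeta)$. By \eqref{expmom} its first two derivatives converge for $|\zeta|\le1$. Both symbols annihilate $\gamma^0$ from either side at $\zeta=0$, and the real parts of their $(\gamma^0,\gamma^0)$ entries are even in $\zeta$. So the inequality of Lemma~\ref{lem:boltz} holds for the symbol of $\cD$, with $c/2$. To get (G6), take for $f$ the part of $\tau(X)$ with $|\zeta|\le1$.
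\end{proof}

\section{Intensity diffuses to the surviving ports}\label{sec:det}

Fix a good medium at level $k$. We will keep a set $A'$ of ports and {\it close} those in $B=A\setminus A'$, that is, replace $\Sigma_a$ by $\lambda v_a$. In this section we choose $A'$ and study the classical transport problem which predicts the outcome.

\subsection{Choice of the survivors}
We are given a possibly empty set $\Omega\subset\Z^3$ of {\it marked} sites. In each ball of radius $\ell^2$ it is covered by $J$ balls of radius $\ell^{5/M}$. If $\Omega\ne\emptyset$, we assume $\lambda^{-2}\le\ell^{1/M}$.

Let $A^\times$ consist of the ports within $\bar R\log^2\ell$ of $\Omega$, together with those whose $s$-cube touches the boundary of its $s_{k+6}$-cube. A ball of radius $R'$ contains $\prec N$ of them. In each dyadic $s'$-cube pick one of the $K$ dyadic $s$-subcubes, uniformly and independently. Let $A'$ consist of the ports of $A\setminus A^\times$ in picked subcubes.

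By \eqref{entries} and Bernstein's inequality, a special case of Lemma~\ref{lem:freed} below, each of the following holds with high probability for any given $a\in A$:
\begin{equation}\label{thin}
\begin{gathered}
\lambda^2\sum_{b\in A'}|F_{ab}|^4\le2K^{-1}\ell^{-3/5},\\
\big|\cL\big(1_{A'}X-K^{-1}1_{A\setminus A^\times}X\big)_a\big|_*\le\ell^{-1/10}\qquad(X=1,\gamma).
\end{gathered}
\end{equation}
The same is true of the lower bound in (G1) at level $k+1$ for any given $\ell'$-cube. Section~\ref{sec:step} will arrange that these bounds hold everywhere, and we assume this until then. Schur's test gives
\begin{equation}\label{half}
\|\cP1_{A'}\|+\|1_{A'}\cP\|+\|\cQ1_{A'}\|+\|1_{A'}\cQ\|\le CK^{-1/2}.
\end{equation}

\subsection{Energy estimates}
The next lemma is where the transience of three-dimensional diffusion is used.

\begin{lemma}\label{lem:energy}
(a) If $X$ vanishes on $A'$, then $\|X\|_2^2\le CK\cE_A(X)$.

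(b) $|YX|\le C(\|Y\|_2+N^{-1/2}\|Y\|_1)\,\cE_A(X)^{1/2}$.

(c) If $\cR$ has range $b\ge\ell$ and satisfies \eqref{sumzero}, then
\[
|(X,\cR X)|\le C(b/\ell)^2(\|\cR\|+\ell^{-1})\,\cE_A(X).
\]
Parts (b) and (c) only use that each $s$-cube contains at most one port.
\end{lemma}

\begin{proof}
The averages $f_Q$ over a dyadic cube of side $t$ and over its parent differ by at most $Ct^{-1/2}$ times the norm of $\nabla f$ on the parent. Summing upwards gives $|f_Q|\le Ct^{-1/2}\|\nabla f\|$. Summing downwards from $s$ and using Poincar\'e's inequality gives, for $Q$ of side $t\ge\ell$,
\begin{equation}\label{trace}
\sum_{a\in A\cap Q}|f(a)-f_Q|^2\le C(1+t^2s^{-3})\|\nabla f\|_Q^2\le C(t/\ell)^2\ell_0^2\|\nabla f\|_Q^2 .
\end{equation}
With $t=\ell$ these two bounds prove (b).

For (a) let $Q$ have side $\ell'$. The bound \eqref{trace} for $A'$ yields
\[
N'f_Q^2\le C\sum_{A'\cap Q}f^2+C\ell_0^2\|\nabla f\|_Q^2 .
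\]
Now use \eqref{trace} for $A$ and $\#(A\cap Q)\le KN'$.

For (c) use cubes of side about $b$, and write $X=X'+\sum_Qf_Q1_Q\gamma^0$. For nearly optimal $f$, both $\|X'\|_2^2$ and the sum of $(b/s)^3(f_Q-f_{Q'})^2$ over adjacent cubes are at most $C(b/\ell)^2\cE_A(X)$. By \eqref{sumzero}, the piecewise constant part contributes
\[
-\tfrac12\sum_{Q,Q'}(f_Q-f_{Q'})^2\,(1_Q\gamma^0,\cR1_{Q'}\gamma^0).
\]
In the mixed terms, too, only the differences $f_Q-f_{Q'}$ occur. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

For $S\subset B$ let $\cP_S=1_S\cP1_S$ and $\cG_S=\cP+\cP1_S(1-\cP_S)^{-1}1_S\cP$. Put $\cG=\cG_B$.

\begin{lemma}\label{lem:kron}
The inverse $(1-\cP_S)^{-1}$ exists, preserves order, increases with $S$, and has norm at most $CK$. Its entries, and those of $\cG_S$, are at most $CK\exp(-c|a-b|/\sqrt K\bar R)$. Moreover,
\begin{align}
\|Y\cG_S\|_2&\le CK^{-1/4}\|Y\|_2+CK^{5/6}N^{-1/2}\|Y\|_1,\label{smooth}\\
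\|Y1_{A'}\cG1_{A'}\|_2&\le CK^{-1/2}\|Y\|_2+CN^{-1/2}\|Y\|_1.\label{smooth2}
\end{align}
As operators on $\ell^\infty$, $\|\cG1_{A^\times}\|\prec K^{5/6}$ and $\|\cG\|\le K^2$.
\end{lemma}

\begin{proof}
For $0\le t\le1$ we have $\mathcal B(1-t\cP)\mathcal A=t\cD+(1-t)\mathcal{BA}$. By (G6) and Lemma~\ref{lem:energy}(a), its form is at least $c/K$ on fields supported in $S$. So $\|(1-t\cP_S)^{-1}\|\le CK$. Preservation of order passes from $t=0$ to $t=1$ by successive Neumann series. Monotonicity in $S$ follows from the resolvent identity.

For the decay we follow Davies \cite{Davies}. Let $\phi$ be bounded, with Lipschitz constant $\alpha\le1/\bar R$. In $e^\phi\cD e^{-\phi}-\cD$ the first order term has entries $(\phi_a-\phi_b)\cD_{ab}$. By symmetry its form vanishes on fields $f\gamma^0$. Since $\|X^\perp\|_2^2\le\cE_A(X)$,
\begin{align*}
(X,e^\phi\cD e^{-\phi}X)&\ge c\,\cE_A(X)-C\alpha\bar R\|X^\perp\|_2\|X\|_2-C\alpha^2\bar R^2\|X\|_2^2\\
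&\ge\tfrac c2\cE_A(X)-C\alpha^2\bar R^2\|X\|_2^2 .
\end{align*}
Take $\alpha$ to be a small multiple of $1/\sqrt K\bar R$.

By (G6) and Lemma~\ref{lem:energy}(a),(b),
\begin{equation}\label{nash}
\|Y1_S(1-\cP_S)^{-1}\|_2\le CK^{1/2}\big(\|Y\|_2+N^{-1/2}\|Y\|_1\big).
\end{equation}
With \eqref{half} this gives \eqref{smooth2}. Next let $Y_i=Y\cP(1_S\cP)^{i-1}$, so that
\[
Y\cG_S=Y_1+\dots+Y_m+Y_m1_S(1-\cP_S)^{-1}\cP .
\]
We have $\|Y_i\|_1\le C^i\|Y\|_1$, and (G5) gives $\|Y_i\|_2\le K^{-i/4}\|Y\|_2+C^iK^{1/3}N^{-1/2}\|Y\|_1$. Taking $m=3$ and using \eqref{nash} proves \eqref{smooth}.

Taking $m$ of order $1/\delta$ splits each row of $\cG$ into a part with $\ell^1$ norm $\prec1$ and a part with $\ell^2$ norm $\prec K^{5/6}N^{-1/2}$. The row is negligible beyond distance $R'$. Within that distance lie $\prec K^{3/2}N$ ports, of which $\prec N$ belong to $A^\times$. This gives the bounds on $\ell^\infty$.
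\end{proof}

\begin{lemma}\label{lem:super}
The field $h=(1-\cP_B)^{-1}1_B$ satisfies $0\le h\le2+CK\gamma$. Furthermore,
\[
\cG1_{A'}\le\beta_k\gamma+CK^{-1/7}.
\]
Within distance $\bar R$ of $\Omega$ one has $\cG1_{A'}\le C\gamma+\ell^{-1}$.
\end{lemma}

\begin{proof}
We have $\cG=(1+\cG1_B)\cP$, and $\cP\gamma=\gamma$ implies $\cG(1_{A'}\gamma)=\gamma$. By \eqref{thin} and Lemma~\ref{lem:kron},
\[
\cG(1_{A'}X)=K^{-1}\cG X+O(K^{-1/7})\qquad(X=1,\gamma).
\]
Thus $K^{-1}\cG\gamma=\gamma+O(K^{-1/7})$. By \eqref{bright}, $\cG1\le(1+\cG)(\beta_k\gamma+CK^{-9/10})$. After absorbing the last term, $K^{-1}\cG1\le\beta_k\gamma+CK^{-1/7}$. This proves the second claim and $h\le CK$. Then $h\le1+\cP1+CK\cP^21$, and \eqref{bright} gives the first claim.

There are no survivors near $\Omega$. So there $\cG1_{A'}=(\cP1_B)^m\cG1_{A'}\le C\cP^m1$ for any fixed $m$, up to negligible terms. Use \eqref{bright} once more.
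\end{proof}

\section{Closing ports}\label{sec:close}

We now show that the prediction of Section~\ref{sec:det} is locally correct. The tool is the matrix Freedman inequality \cite{Tropp}, in a dimension-free form as in \cite{Minsker}. Vectors count as operators with one column.

\begin{lemma}\label{lem:freed}
Let $\cM_j=\sum_{i\le j}d_i$, $j\le\ell^C$, be an operator-valued martingale with $|d_i|\le\ell^C$ and predictable bounds $\|d_i\|\le b_i$. Let
\[
\mathsf v_j=\Big\|\sum_{i\le j}\E_{i-1}d_i^*d_i\Big\|+\Big\|\sum_{i\le j}\E_{i-1}d_id_i^*\Big\| .
\]
For $u\ge4$, with probability at least $1-\ell^Ce^{-u}$, one has for all $j$
\[
\|\cM_j\|^2\le Cu^2\big(\mathsf v_j+\max_{i\le j}b_i^2+\ell^{-100}\big).
\]
\end{lemma}

\begin{proof}
By dilation and compression we may assume that the $d_i$ are Hermitian matrices. Suppose first that $\|d_i\|\le1$, and let $V_j=\sum_{i\le j}\E_{i-1}d_i^2$. Then $\tr\exp(\cM_j-V_j)$ is a supermartingale \cite{Tropp}. With $f(x)=e^x-1-x\ge0$ it follows that $\E\tr f(\cM_j-V_j)\le\E\tr V_j$ at stopping times. Hence the probability that $\|\cM_j\|\ge u$ and $\|V_j\|\le1$ for some $j$ is at most $Ce^{-u}\sum\E|d_i|^2$. Apply this to $\cM/t$, stopped before $b_i>t$, for dyadic $t\in[\ell^{-50},\ell^C]$.
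\end{proof}

Unless stated otherwise we take $u=\log^2\ell$.

Let $Q$ be a cube of side $R'$ centered at a lattice point, and let $r(x)$ be the distance to its center. Put $B_Q=B\cap Q$ and $\bT_Q=\bigoplus_{a\in B_Q}T_a$. The effect of closing $B_Q$ is described by
\[
F^Q=F(1+\bT_QF)^{-1},\qquad\cT_Q=(1+\bT_QF)^{-1}\bT_Q .
\]
We write $\cL[F^Q]$, $\cP[F^Q]$, $\cQ[F^Q]$ for the operators formed with $F^Q$ in place of $F$ and with the same $T_a$.

\begin{proposition}\label{prop:close}
With high probability $F^Q$ exists and, for all $a,b\in A$:
\begin{itemize}
\item[(i)] $|F^Q_{ab}-F_{ab}|+|\tr F^Q_{aa}|\le\ell^{-0.285}$ and $\lambda^2\|F^Q\|\le3K^2$;
\item[(ii)] $F^Q_{ab}$ is negligible if $|r(a)-r(b)|\ge\varrho/2$;
\item[(iii)] $\lambda^2\sum_{b\in A'}|F^Q_{ab}|^4\le CK^{-2/5}\ell^{-3/5}$;
\item[(iv)] $(\cL[F^Q]1_{A'})_a\le(\beta_k+CK^{-1/7})\rho_a+C/K$, and its trace is at most $\beta\tr\rho^0+o(1)$;
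\item[(v)] on $A'\times A'$, $\|\cP[F^Q]-\cG_{B_Q}\|\le C\ell^{-1/25}$ and $\|\cQ[F^Q]\|\le CK^{-1/2}$.
\end{itemize}
\end{proposition}

A symmetric change of a matrix on the ports is called {\it small} if its entries and the traces of its diagonal entries are at most $\ell^{-0.28}$, its columns have Hilbert--Schmidt norm at most $\lambda^{-1}\ell^{-1/7}$, and its norm is at most $\lambda^{-2}K^2$. By Schur's test, small changes preserve (iii)--(v), with larger $C$.

\begin{proof}
Divide $Q$ into $\prec K^{1/2}$ concentric shells of thickness $\bar R$. Enumerate $B_Q$ as $c_1,\dots,c_m$, shell by shell from the inside out, and in uniformly random order within each shell. Let $A_j=A\setminus\{c_1,\dots,c_j\}$. Define the martingale
\begin{equation}\label{flow}
F_0=F,\qquad F_j=F_{j-1}-F_{j-1}T_{c_j}F_{j-1}.
\end{equation}
We stop it when one of the bounds
\begin{equation}\label{stop}
|F_j(a,b)-F_{ab}|\le\ell^{-0.29},\quad\lambda^2\sum_b|F_j(b,a)|^2\le K^{3/2},\quad\lambda^2\|F_j\|\le2K^2
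\end{equation}
first fails. Before that time \eqref{entries} holds for $F_j$. In Steps 1--4 we show that, with high probability, \eqref{stop} at all earlier times implies \eqref{stop} at time $j$.

The recursion \eqref{flow} neglects the diagonal of $F_{j-1}$. Precisely, put
\[
\tilde\bT_j=\bigoplus_{i\le j}T_{c_i}\big(1-F_{i-1}(c_i,c_i)T_{c_i}\big)^{-1}.
\]
Its blocks differ from the $T_{c_i}$ by at most $C\lambda^2\ell^{-0.29}$, and
\begin{equation}\label{dyson}
F_j=F(1+\tilde\bT_jF)^{-1}=F-F\tilde\bT_jF_j .
\end{equation}
By (G7), row $b$ of $F_j-F$ thus decays exponentially, on the scale $R$, in the distance from $b$ to the closed ports. So union bounds are only needed for sites in the double of $Q$.

Because of the random order, the conditional variance of a step is an average over the remaining ports $c$ of the current shell. If the sum of these variances over all $c\in A_j$ is always at most $t$, then
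\begin{equation}\label{order}
\mathsf v_j\prec K^{1/2}t .
\end{equation}

{\it Step 1: fluctuations of intensities.} Write $\mathsf F=F_{j-1}$ and let $X$ be a field. Closing $c$ changes $\lambda^2(\mathsf F^*X\mathsf F)_{aa}$ by terms linear in $T_c$, which have mean zero, and by a quadratic term. Their trace norms are at most
\[
C\lambda^3|\mathsf F_{ca}|\,|(\mathsf F^*X\mathsf F)_{ca}|\qquad\text{and}\qquad C\lambda^4|\mathsf F_{ca}|^2\sum_b\|X_b\||\mathsf F_{bc}|^2 .
\]
Square the first expression and sum over $c$. For $|c-a|>\ell^{1/4}$ use $|\mathsf F_{ca}|\le2K\ell^{-1/16}$ and the bound on $\|\mathsf F\|$. For the other $c$ use the last bound in \eqref{entries}. The result is at most
\[
K^C\ell^{-1/8}\lambda^2\sum_b\|X_b\|^2|\mathsf F_{ba}|^2 .
\]
For the second expression use that $\lambda^4|\mathsf F_{ca}|^4$ has row and column sums at most $K^C\ell^{-1/3}$. Altogether, the squared changes sum over $c$ to at most $K^C\ell^{-1/8}\sup\|X_b\|^2$, and over $(a,c)$ to at most $K^C\ell^{-1/8}\sum\|X_b\|^2$. This remains true if $X_c$ is deleted when $c$ is closed, since that alters $(\mathsf F^*X\mathsf F)_{ca}$ by at most $\|X_c\||\mathsf F_{ca}|$.

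For $\cP_j=\cP[F_j]$ we therefore have
\begin{equation}\label{ricc}
\cP_j=\cP_{j-1}+\cP_{j-1}1_{c_j}\cP_{j-1}+\cN_j ,
\end{equation}
with martingale differences $\cN_j$. Since $F_j^T=F_j$, the estimates above also apply to $\cN_j^*$. Lemma~\ref{lem:freed} and \eqref{order} give
\begin{equation}\label{noise}
\Big\|\sum_{i\le j}1_{A_i}\cN_i1_{A_i}\Big\|\le\ell^{-1/20}.
\end{equation}
The same holds for $\cQ[F_j]$.

{\it Step 2: supersolutions.} Let $X,Z\ge0$ be fixed fields, with $Z$ supported in $B_Q$. Suppose that $Z\ge\cP(X+Z)+z$ on $B_Q$, for a scalar function $z>0$. Put $X_j=X+Z1_{A_j}$ and $\Phi_j=\cL[F_j]X_j$. Expanding \eqref{flow} gives
\begin{equation}\label{super}
\Phi_j(a)+\lambda^2\sum_{i\le j}F_{i-1}(c_i,a)^*E_iF_{i-1}(c_i,a)=\Phi_0(a)+\cM_j(a),
\end{equation}
where $\cM_j(a)$ is a martingale and
\[
E_i=Z_{c_i}-(\cP_{i-1}X_i)_{c_i}\ge Z_{c_i}-\cS\Phi_{i-1}(c_i).
\]
By Step 1, $|\cM_j(a)|_*\le\ell^{-1/20}$ if the fields are bounded by $K^C$. If $E_1,\dots,E_{j-1}\ge0$, then \eqref{super} shows that $E_j\ge z(c_j)-C\|\cM_{j-1}(c_j)\|$. By induction, $E_j\ge z(c_j)/2$ for all $j$, provided $z\ge\ell^{-1/30}$.

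Apply this with $X=1$, $Z=Ch1_{B_Q}$ and $z=1$. By Lemma~\ref{lem:super} and (G4),
\begin{equation}\label{mass}
\begin{gathered}
\cL[F_j]1\le CK\rho+CK^{-9/10},\\
\lambda^2\sum_b|F_j(b,a)|^2+\lambda^2\sum_{i\le j}|F_{i-1}(c_i,a)|^2\le CK .
\end{gathered}
\end{equation}
This improves the second bound in \eqref{stop}. Apply it also with
\begin{equation}\label{pair}
X=1_{A'},\qquad Z=1_{B_Q}(\cG1_{A'}+\ell^{-1/30}h),\qquad z=\ell^{-1/30}.
\end{equation}
By \eqref{thin}, Lemma~\ref{lem:super} and (G4), this gives (iv) for $F_j$.

{\it Step 3: fourth moments.} We read \eqref{ricc} as Gaussian elimination. Let $S=\{c_1,\dots,c_j\}$ and
\[
\mathsf U=\sum_{i\le j}1_{c_i}\cP_{i-1}1_{A_i},\qquad\mathsf L=\sum_{i\le j}1_{A_i}\cP_{i-1}1_{c_i}.
\]
Both preserve order and are strictly triangular. Sum \eqref{ricc} for each entry until one of its two indices is closed. This gives
\begin{equation}\label{LU}
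\mathsf L+\mathsf U-\mathsf L\mathsf U+1_{A_j}\cP_j1_{A_j}=\hat\cP,
\end{equation}
where $\hat\cP=\cP+\sum_{i\le j}(1_{A_i}\cN_i1_{A_i}-1_{c_i}\cP_{i-1}1_{c_i})$. Form $\hat\cG_S$ from $\hat\cP$. By \eqref{noise} and Lemma~\ref{lem:kron}, $\|\hat\cG_S-\cG_S\|\le\ell^{-1/25}$.

From \eqref{LU} we read off $1-\hat\cP_S=(1-\mathsf L_S)(1-\mathsf U_S)$, and $\hat\cG_S=\cP_j$ on $A_j\times A_j$. This gives the first part of (v) for the final matrix $F_m$. The same computation for $\cQ$, with (G5) and \eqref{half}, gives the second part.

Fix $a$. Let $w_a(b)$ be the functional given by $F_i(b,a)F_i(b,a)^*$, where $i\le j$ is the last time with $b\in A_i$. Let $y=w_a\mathsf U$. Then $y(b)$, evaluated at the identity, is the predictable quadratic variation of the entry $(b,a)$ up to that time, conditional on the order. By Lemma~\ref{lem:freed},
\begin{equation}\label{pointw}
\|w_a(b)\|\prec|F_{ba}|^2+\|y(b)\|+e(b),\qquad\|e\|_2\le\ell^{-1/7}\|w_a\|_2+\ell^{-50}.
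\end{equation}
Here $e(b)$ accounts for the largest squared jump, which is bounded by the maximum of $C\lambda^2|F_{i-1}(b,c_i)|^2\|w_a(c_i)\|$, and we used \eqref{entries}. By \eqref{LU},
\[
(w_a-y)1_S\hat\cG_S=y+w_a1_S(1-\mathsf L_S)^{-1}\mathsf L_S\ge y\ge0 .
\]
By \eqref{mass}, $\|w_a\|_1+\|y\|_1\le K^C\lambda^{-2}$. So \eqref{smooth} gives
\[
\|y\|_2\le CK^{-1/4}(\|w_a\|_2+\|y\|_2)+K^C\ell^{-1/2}.
\]
Combining this with \eqref{pointw} and (G3), we find
\[
\lambda\|w_a\|_2\prec\ell^{-3/10},\qquad\lambda\|y\|_2\prec K^{-1/4}\ell^{-3/10}.
\]
Now \eqref{pointw} and \eqref{thin} give (iii) for $F_j$. Another use of Lemma~\ref{lem:freed} gives
\[
|F_j(b,a)-F_{ba}|^2\prec\lambda^2\|w_a\|_2\|w_b\|_2+\ell^{-100}\prec\ell^{-3/5},
\]
and the same bound for $|\tr F_j(a,a)|^2$. This improves the first bound in \eqref{stop}.

{\it Step 4: the operator norm.} Let $i<j$, $\psi=F_if$ and $\varphi=f-\tilde\bT_i\psi$. By \eqref{dyson}, $1_AG\varphi=\psi+g\varphi$. Ward's identity says
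\[
\langle\psi+g\varphi,\Gamma(\psi+g\varphi)\rangle=\im\langle\varphi,\psi+g\varphi\rangle .
\]
At a closed port, with $\varphi_c=-T_c\psi_c$, the two sides would agree by \eqref{optical}. Collecting the errors,
\[
\langle\psi,1_{A_i}\Gamma\psi\rangle\le C\big(\|f\|^2+\|f\|\|\psi\|+\lambda^2\ell^{-0.29}\|\psi\|^2\big)\le C\lambda^{-2}K^2\|f\|^2 .
\]
The increments $d_c=-F_iT_cF_i$ are symmetric and have norm at most $C\lambda^{-1}K^{3/2}$. By \eqref{mass},
\[
\sum_{c\in A_i}\E d_c^*d_c=F_i^*1_{A_i}(\cP_i1)F_i\le F_i^*1_{A_i}(CK\gamma+CK^{-9/10})F_i\le C\lambda^{-4}K^{3.1}.
\]
By \eqref{order}, $\lambda^2\|F_j-F\|\prec K^{1.8}$. Hence the process is not stopped.

{\it Step 5: decay.} Let $\phi=r/(\sqrt KR\log^5\ell)$. Use Step 2 with $X=0$, $z=e^\phi$ and $Z=(1-\cP_{B_Q})^{-1}1_{B_Q}e^\phi$. By Lemmas~\ref{lem:kron} and \ref{lem:super}, $Z\le CKe^\phi$.

As long as $c\in B_Q$ is not closed, all closed ports have $r\le r(c)+\bar R$. By \eqref{dyson}, the part of $Z$ with $r>r(c)+3\bar R$ then contributes negligibly to $\cM_j(c)$. So $|\cM_j(c)|_*\le\ell^{-1/20}e^{\phi(c)}$ until $c$ is closed, and again $E_j\ge z(c_j)/2$.

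Stopped before this last inequality fails, the trace of \eqref{super} is a non-negative martingale. By Markov's inequality, with high probability,
\[
|F_{i-1}(c_i,a)|^2\le\exp\big(2\log^2\ell+\phi(a)-\phi(c_i)\big).
\]
Let $r(b)\ge r(a)+\sqrt KR\log^8\ell$ and consider $\sum_iF_{i-1}(b,c_i)T_{c_i}F_{i-1}(c_i,a)$. If $r(c_i)\le r(b)-3\bar R$, the first factor is negligible by \eqref{dyson}. Otherwise the last factor is. So $F_m(b,a)$ is negligible.

{\it Step 6: the true closure.} Let $\Delta_Q=\bT_Q-\tilde\bT_m$. Then $F^Q=F_m(1+\Delta_QF_m)^{-1}$ and $\|\Delta_QF_m\|\le CK^2\ell^{-0.29}$. By \eqref{stop}, $F^Q-F_m$ is a small change whose entries have trace norm at most $K^2\ell^{-0.29}$. This proves (i) and (iii)--(v). For (ii), truncate the Neumann series after $\log\ell$ terms and use Step 5.
\end{proof}

We also need to follow waves which start near the marked set. We write $X\lesssim Y$ for $X\le\ell^{C/M}Y$. If $\Omega\ne\emptyset$, then $K\lesssim1$ and $\lambda^{-1}\lesssim1$.

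\begin{proposition}\label{prop:source}
Let $\mathcal V\subset\ell^2(A;\hh)$ be a fixed subspace of dimension $\lesssim1$ whose elements are supported within $\bar R$ of $\Omega$. With high probability, for all $\psi\in\mathcal V$, the vector $\psi'=1_{A'}(1-F\cT_Q)\psi$ satisfies
\begin{gather*}
\|\psi'\|\lesssim\|\psi\|,\qquad\|\psi'\|_\infty\lesssim\ell^{-1/6}\|\psi\|,\\
\big(\|\psi'\|^2-C\langle\psi,\gamma\psi\rangle\big)_++|\langle\bar\psi,\cT_Q\psi\rangle|\lesssim\|\psi\|\big(\|\psi\|_\infty+\ell^{-1/30}\|\psi\|\big).
\end{gather*}
\end{proposition}

\begin{proof}
It suffices to treat an $\ell^{-10}$-net of unit vectors. Its logarithmic size is $\lesssim1$, so we may use Lemma~\ref{lem:freed} with $u\lesssim1$.

Adjoin $\psi$ to $F$ as a further column, and $\psi^T$ as a further row. Under \eqref{flow} the column becomes
\[
\psi_j=\psi_{j-1}-F_{j-1}T_{c_j}\psi_{j-1}=(1-F_j\tilde\bT_j)\psi ,
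\]
so $\|\psi_j\|\lesssim1$. By \eqref{entries} and \eqref{order}, $\|\psi_j-\psi\|_\infty\lesssim\ell^{-1/6}$. The new diagonal entry has increments $-\langle\bar\psi_{j-1},T_{c_j}\psi_{j-1}\rangle$. Their squares sum over $c$ to $\lesssim\|\psi_{j-1}\|_\infty^2$.

With $X_j$ from \eqref{pair}, the quantity $\langle\psi_j,X_j\psi_j\rangle$ has drift $-\langle\psi_{j-1}(c_j),E_j\psi_{j-1}(c_j)\rangle\le0$. The squares of its martingale increments also sum to $\lesssim\|\psi_{j-1}\|_\infty^2$. By Lemma~\ref{lem:super}, its initial value is at most $C\langle\psi,\gamma\psi\rangle+CK\ell^{-1/30}$. Finally, Step 6 changes all these quantities by $\lesssim\ell^{-0.29}$.
\end{proof}

\section{From one scale to the next}\label{sec:step}

In infinite volume the estimates above fail somewhere. At such places we use substitutes for the true random variables and call the sites {\it defects}. Defects are repaired at a much larger scale.

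Let $k_0=0$, let $k_{j+1}$ be the least $k$ with $\ell_k\ge\ell_{k_j}^{M^2}$, and let $L_j=\ell_{k_j}^4$. The steps $k\to k+1$ with $k_j\le k<k_{j+1}$ form the $j$-th {\it epoch}. Let $D_j$ be the set of defects at its beginning, with $D_0=\emptyset$.

Let $\Omega_j$ consist of those $x\in D_j$ for which the ball of radius $L_{j+1}$ about $x$ does not contain $J$ points of $D_j$ at mutual distances greater than $10L_j$. In the steps of the epoch with $\ell_k\ge\ell_{k_j}^M$ we take $\Omega=\Omega_j$, and in the others $\Omega=\emptyset$. The requirements of Section~\ref{sec:det} are met. A {\it cluster} is a component of $\Omega$ when sites at distance at most $10\varrho$ are joined. It has diameter at most $12J\varrho$ and $\lesssim1$ sites.

\subsection{Closing everywhere}
The following device is a variant of Beck's approach to the local lemma \cite{Beck}.

Suppose that independent variables are grouped in blocks of side about $R'$. To each block is attached a bad event of negligible probability, depending on boundedly many nearby blocks. Go through the blocks in a fixed order. Accept the true values in a block unless they multiply the conditional probability of some bad event by more than $\ell^{301M^4}$. In that case the block {\it fails}. We then use the first acceptable one in a sequence of independent copies, and declare all sites of the block to be defects.

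By Markov's inequality,
\begin{equation}\label{fail}
\PP(\text{a given block fails}\mid\text{the past})\le\ell^{-300M^4}.
\end{equation}
In the end every bad event has conditional probability less than one, so none occurs.

We apply this first to the choice of survivors, with the sums in \eqref{thin} cut off at distance $\bar R$. We then apply it to the $v_a$, $a\in B$, so that the conclusions of Proposition~\ref{prop:close} hold for all $Q$. For each cluster we also require those of Proposition~\ref{prop:source}, with $Q$ centered in the cluster and $\mathcal V$ as in Lemma~\ref{lem:spread} below. The variables $v_a$, $a\in A'$, are never inspected, so they remain independent of the past.

Let $\bT=\bigoplus_{a\in B}T_a$, and let $Q_a$ be the cube centered at $a$. Then
\[
(1+\bT F)\sum_a(1-\bT_{Q_a}F^{Q_a})1_a=1+\sum_a(\bT-\bT_{Q_a})F^{Q_a}1_a .
\]
By (ii) and (G7) the last sum is negligible in $[\,\cdot\,]_\varrho$. So $1+\bT F$ has a right inverse, and by symmetry it is invertible. The matrix $F^B=F(1+\bT F)^{-1}$ has range $\varrho$. By the resolvent identity it agrees with $F^Q$, up to negligible errors, on the columns within $R'/4$ of the center of $Q$. The same holds for $\cG$ and $\cG_{B_Q}$.

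Covering space by such cubes with bounded overlap, we obtain (i) and (iii)--(v) for $F^B$ and $\cG$, with larger constants. The closed medium $\hat H^{(1)}$ has the resolvent
\[
G^{(1)}=G-G(1+\bT F)^{-1}\bT G ,
\]
which equals $g+F^B$ on $A'\times A'$. It has range $2\varrho$ and satisfies the two norm bounds of (G7) with $R'$ and $\Theta\ell^C$.

\subsection{Repairing defects}
This subsection concerns the last step of an epoch.

\begin{lemma}\label{lem:spread}
Let $\varphi$ be supported in a cluster, and put $\mathsf m(\varphi)=\im\langle\varphi,G^{(1)}\varphi\rangle+\ell^{-10p}\|\varphi\|^2$. Then
\[
\|1_{A'}G^{(1)}\varphi\|^2\le C\lambda^{-2}\mathsf m(\varphi),\qquad\|1_{A'}G^{(1)}\varphi\|_\infty^2\lesssim\ell^{-1/3}\mathsf m(\varphi).
\]
\end{lemma}

\begin{proof}
Let $k_*$ be the first step with $\Omega=\Omega_j$, so that $\ell_{k_*}\le\ell_k^{3/M}$. After that step no port is near $\Omega$.

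Consider solutions of $(-\Delta+\hat V-E)f=0$ in a cube of side $3$, and restrict them to the central cell. This restriction factors through any number of nested cubes. By Caccioppoli's inequality and Weyl's law, each factor has $i$-th singular value $O(i^{-1/3})$. So the singular values of the restriction decay faster than any power. Hence, in each later step and for each cluster $\Xi$, the operator $1_AG1_\Xi$ is negligibly close, in trace norm, to an operator of rank $\lesssim1$ with values supported within $\bar R$ of $\Xi$. Its image is the space $\mathcal V$ used above.

Since $\im G^{(1)}$ is real, it suffices to treat real unit vectors $\varphi$. Let $G_i$ and $A_i$ now refer to level $i$, with $G^{(1)}$ in place of $G_{k+1}$. Put
\[
\mathsf a_i=\|1_{A_i}G_i\varphi\|^2,\qquad\mathsf m_i=\im\langle\varphi,G_i\varphi\rangle=\langle G_i\varphi,\Gamma G_i\varphi\rangle .
\]
At level $i$ the support of $\varphi$ consists of at most $J$ clusters, whose fields overlap negligibly. The retuning in Section~\ref{sec:retune} changes the field on the ports by a relative amount at most $\ell_i^{-1/4}$, and $\mathsf m_{i+1}$ by at most $\ell_i^{-1/4}\mathsf a_{i+1}$. So Proposition~\ref{prop:source}, used in two consecutive steps, gives
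\[
\mathsf a_{i+1}\le\Lambda\mathsf m_i+\ell_i^{-1/40}\mathsf a_{i-1},\qquad|\mathsf m_{i+1}-\mathsf m_i|\le\ell_i^{-1/40}\mathsf a_{i-1},
\]
with $\Lambda=C\lambda^{-2}$ and up to negligible terms.

Let $z_{k_*}=\ell_{k_*}^{3C_1/\delta}$ and $z_i=\ell_i^{-1/100}z_{i-1}$. We claim that
\[
\mathsf a_i\le2\Lambda\mathsf m_i+z_i,\qquad\mathsf a_{i-1}\le4\Lambda\mathsf m_i+2z_{i-1}.
\]
For $i=k_*+2$ this follows from (G7). If it holds for $i$, then $\mathsf m_i\le1.1\,\mathsf m_{i+1}+3\ell_i^{-1/40}z_{i-1}$. Since $7\Lambda\ell_i^{-1/40}z_{i-1}\le z_{i+1}$, it then holds for $i+1$.

Finally, $\log\ell_{i+1}-\log\ell_i\le\delta\log\ell_i$. For a large absolute $M$ and small $\delta$ we therefore have $z_k\le\ell_k^{-1/(200\delta)}\le\ell_k^{-11p}$. The case $i=k+1$ gives the first assertion. The second follows because its left side is $\lesssim\ell^{-1/3}\mathsf a_k$, up to a negligible term.
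\end{proof}

For a cluster $\Xi$ let $W=\sum_{x\in\Xi}(\lambda v_x-\hat V_x)$, with the true $v_x$. We call $\Xi$ {\it repairable} if
\begin{equation}\label{nonres}
\|f\|\le\ell^{p+1}\big(\|(\hat H^{(1)}+W-E)f\|+\|1_{A'}f\|\big)
\end{equation}
for all $f\in H^2$ supported within $9\varrho$ of $\Xi$. This test does not involve the $v_a$ at surviving ports. We add $W$ on all repairable clusters and remove them from the set of defects.

\begin{lemma}\label{lem:repair}
The repaired medium has a resolvent $G^{(2)}$ of range $R'$. It satisfies the norm bounds of (G7) with $R'$ and $\Theta^3\ell^{Cp}$. On $A'\times A'$, $G^{(2)}-G^{(1)}$ is a small change whose entries have trace norm at most $\ell^{-0.29}$.
\end{lemma}

\begin{proof}
Write $G$ for $G^{(1)}$ and consider one cluster. Suppose that $\varphi=W(y-G\varphi)$. As $W$ is real,
\begin{equation}\label{flux}
\mathsf m(\varphi)\le|\langle\varphi,y\rangle|+\ell^{-10p}\|\varphi\|^2 .
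\end{equation}
We have $(\hat H^{(1)}+W-E)G\varphi=Wy$. Apply \eqref{nonres} to $G\varphi$, cut off smoothly at distance $8\varrho$, where it is negligible. By Lemma~\ref{lem:spread}, $\|\varphi\|\le\ell^{p+2}(\|y\|+\mathsf m(\varphi)^{1/2})$. Hence $\|\varphi\|\le\ell^{3p}\|y\|$ by \eqref{flux}. By the Fredholm alternative, $\cT_\Xi=(1+WG)^{-1}W$ exists and has norm at most $\ell^{3p}$.

Different clusters are negligibly coupled. So $G^{(2)}=G-\sum_\Xi G\cT_\Xi G$, up to an error which is negligible in $[\,\cdot\,]_{R'}$. This proves the first two claims.

Now let $y=Gf$, with $f$ supported on ports within $3\varrho$ of $\Xi$. Other ports contribute negligibly. Applying \eqref{nonres} to $Gf-G\varphi$ gives $\|\varphi\|\le\ell^{p+2}(\|f\|+\mathsf m(\varphi)^{1/2})$. So \eqref{flux} becomes
\[
\mathsf m(\varphi)\le2|\langle\bar f,G\bar\varphi\rangle|+\ell^{-1}\|f\|^2 .
\]
By Lemma~\ref{lem:spread}, $\mathsf m(\varphi)\le C\lambda^{-2}\|f\|^2$. If $f$ sits at a single port, then even $\mathsf m(\varphi)\lesssim\ell^{-1/3}\|f\|^2$.

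Apply Lemma~\ref{lem:spread} once more, to $G\cT_\Xi Gf=G\varphi$. On the ports, $G\cT_\Xi G$ has norm at most $C\lambda^{-2}$, columns of norm $\lesssim\ell^{-1/6}$, and entries of norm $\lesssim\ell^{-1/3}$. Up to a negligible error its rank is $\lesssim1$. So the last two bounds also hold in trace norm.
\end{proof}

In the other steps of an epoch we set $G^{(2)}=G^{(1)}$.

\subsection{Retuning}\label{sec:retune}

\begin{proposition}\label{prop:step}
The operators $\Sigma_a$, $a\in A'$, can be changed by $\prec\lambda^2\ell^{-0.285}$ in Hilbert--Schmidt norm so that the medium becomes good at level $k+1$.
\end{proposition}

\begin{proof}
Let $\mathsf G=1_{A'}G^{(2)}1_{A'}$. Adding a symmetric field $X$ to $\Sigma$ turns $\mathsf G$ into $\mathsf G(1+X\mathsf G)^{-1}$. Let $\Psi(X)=(\E T_a)_{a\in A'}$, computed in the resulting medium. We use the identity
\[
T'-T=(1-T'g')(U'-U)(1-gT)-T'(g'-g)T .
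\]
In the norm $\sup_a|X_a|$, it shows that $\Psi$ is holomorphic and $O(\lambda^2)$ on the ball of radius $\lambda^2K^{-3}$. It also gives $\Psi(0)=O(\lambda^2\ell^{-0.285})$ and
\[
\Psi'(0)=-(1-\cQ^{(2)})+O(\ell^{-1/4}).
\]
Here $\cQ^{(2)}$ has range $R'$, is bounded on $\ell^\infty$, and has norm at most $CK^{-1/2}$ on $\ell^2$. So a power of order $1/\delta$ has norm at most $\frac12$ on $\ell^\infty$, and $\|\Psi'(0)^{-1}\|\prec1$. By Cauchy's estimate and the contraction principle, $\Psi$ has a zero $X$ of size $\prec\lambda^2\ell^{-0.285}$.

The resulting change of $\mathsf G$ is small. Therefore (G1)--(G5) follow from (i), (iii)--(v) and \eqref{smooth2}. Here we use that $K'/K$ is large, that $K'\le K^{1.01}$, and that $\ell'^{-3/5}=K^{-3/10}\ell^{-3/5}$. For the first bound in (G3), note that $\ell^{-0.28}\le|a-b|^{-1/4}$ if $|a-b|\le\ell^{1.1}$. Larger distances are covered by (G7).

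As to (G7), $X\mathsf G$ has range $R'$ and norm at most $\ell^{-1/4}$. So $[(X\mathsf G)^m]_{R'}\le\frac12$ for an absolute $m$, and retuning multiplies $\Theta$ by at most $\ell^C$. Since $\sum_{i\le k}\log\ell_i\le3\delta^{-1}\log\ell_k$, the steps of an epoch add at most $C\delta^{-1}\log\ell$ to $\log\Theta$. By the end of the epoch, its initial value contributes at most $2C_1M^{-2}\delta^{-1}\log\ell$. The repair triples $\log\Theta$ and adds $Cp\log\ell$, where $p\le1/\delta$. So (G7) persists for a large absolute $C_1$.

It remains to prove (G6). Let $\cD^\flat=\mathcal B(1-1_{A'}\cG1_{A'})\mathcal A$ be the Schur complement of $\cD$ onto $A'$. For a field $X$ on $A'$, let $\tilde X$ be its extension with $\cD\tilde X=0$ on $B$. Then
\[
(X,\cD^\flat X)=(\tilde X,\cD\tilde X)\ge(c_0-\epsilon_k)\cE_A(\tilde X)\ge(c_0-\epsilon_k)\cE_{A'}(X).
\]
The operator $\cD^\flat$ inherits \eqref{sumzero}, and the new operator $\cD'$ satisfies \eqref{sumzero} by Lemma~\ref{lem:ward}. Their difference has range $\prec\ell'$, and norm at most $C\ell^{-1/25}$ by (v). Lemma~\ref{lem:energy}(c), at level $k+1$, completes the proof.
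\end{proof}

\section{Absolutely continuous spectrum}\label{sec:ac}

For every $E\in I$ we now have good media at all levels. Away from the defects, their closed cells carry the true potential. There the ports also belong to the set $A_k^*$ of sites which are selected at all levels up to $k$ by the true choices of subcubes. This set has one uniformly distributed point in each $s_k$-cube. These points are independent of each other and of $H$.

\subsection{Defects disappear}
Let $\ell$ be the scale of the last step of epoch $j$. Call $x$ {\it $j$-resonant} if the Dirichlet restriction of $H$ to the cube of side $\ell^2$ about $x$ has an eigenvalue within $\ell^{-p}$ of $E$. By Weyl's bound, the probability of this has integral at most $C\ell^{6-p}$ over $E\in I$. Let $I_\lambda$ be the set of $E\in I$ with
\begin{equation}\label{res}
\PP(x\text{ is $j$-resonant})\le\ell^{-p/2}\qquad\text{for all }j .
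\end{equation}
By Chebyshev's inequality, $|I\setminus I_\lambda|\le\lambda^n$.

\begin{lemma}\label{lem:rare}
If $E\in I_\lambda$, then $\PP(x\in D_j)\le L_{j+1}^{-4}$.
\end{lemma}

\begin{proof}
Suppose that $x\in\Omega_j$ is not $j$-resonant, and that no other defect lies within $10\varrho$ of its cluster. Then \eqref{nonres} holds. So if $x\in D_{j+1}$, one of three things happens:
\begin{itemize}
\item $x$ is $j$-resonant;
\item a block within $2L_{j+1}$ of $x$ fails in epoch $j$;
\item within $2L_{j+1}$ of $x$ there are $J$ points of $D_j$ at mutual distances greater than $10L_j$.
\end{itemize}
Iterating the third case produces a tree whose leaves are failures and resonances. By induction, the tree for a point of $D_j$ lies within $3L_j$ of that point. So its failed blocks are distinct and its resonant cubes are disjoint.

The probability that all its failures occur is at most the product of the bounds \eqref{fail}. Likewise, the probability that all its resonances occur is at most the product of the bounds \eqref{res}. Give each leaf the square root of its bound as weight. Then the probability of a tree is at most the product of its weights. The sum $t_j$ of these products over all trees for ``$x\in D_j$'' satisfies $t_0=0$ and, by our choice of exponents,
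\[
t_{j+1}\le(5L_{j+1})^{3J}t_j^J+\tfrac12L_{j+2}^{-4}.
\]
Since $L_{j+2}\le L_{j+1}^{2M^2}$ and $J=10M^2$, induction gives $t_j\le L_{j+1}^{-4}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We show that singular spectrum cannot carry the flux which passes between the ports.

Let $m_x(\eta)=\tr\im(H-E-i\eta)^{-1}_{xx}$. For almost every $E$ we have $\sup_{\eta\le1}\E m_0(\eta)<\infty$, and almost surely $m_0(\eta)$ converges as $\eta\downarrow0$. The limit is $\pi$ times the density of the absolutely continuous part of the spectral measure of the cell. Fix such an $E\in I_\lambda$.

It suffices to show that the limit is not almost surely zero. For then, by ergodicity, $m_x(0+)>0$ for some $x$ almost surely, and Fubini's theorem finishes the proof. So assume that $m_0(\eta)\to0$ almost surely. From now on constants may depend on $E$ and $\lambda$.

Fix small $\varepsilon,\zeta>0$. Consider the level $k_j$ for large $j$, and let $\eta=\varepsilon s^{-3}\ge\varepsilon\ell^{-2}$. Let $\Lambda$ be a dyadic cube of side $\ell^3$, put $\nu=|\Lambda|s^{-3}$, and let $H_\Lambda$ be the periodic restriction of $H$. The corresponding $m_x^\Lambda(\eta)$ are identically distributed. By the Combes--Thomas estimate they agree with $m_x(\eta)$ at the center of $\Lambda$, up to $o(1)$.

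Let $\Pi$ be the spectral projection of $H_\Lambda$ for $[E-\eta,E+\eta]$, and let $\mathsf R=(H_\Lambda-E)^{-1}(1-\Pi)$. Then
\[
\operatorname{rank}\Pi\le2\eta\sum_xm_x^\Lambda,\qquad\sum_y|\mathsf R_{xy}|^2\le2m_x^\Lambda/\eta .
\]
Call $x$ {\it quiet} if $m_x^\Lambda\le\zeta$. We use Markov's inequality, the independence of $A_k^*$, and Lemma~\ref{lem:rare}. They show that with positive probability $\Lambda$ has no defects, all but $o(\nu)$ of its ports are quiet, and
\begin{equation}\label{quiet}
\operatorname{rank}\Pi\le C\varepsilon\nu,\qquad\sum_{a\in A\text{ quiet}}\ \sum_{b\in A\setminus\{a\}}|\mathsf R_{ab}|^2\le Cs^{-6}|\Lambda|\frac\zeta\eta=C\frac\zeta\varepsilon\nu .
\end{equation}
Fix such a sample.

Every port satisfies $\sum_b\tr\Gamma_aF_{ba}^*\Gamma_bF_{ba}=\tr\Gamma_a\rho_a\ge c$. By (G1), the middle half of $\Lambda$ contains at least $c\nu$ quiet ports. Taking a random half of them, we find a set $S$ such that
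\[
\Phi=G\Gamma^{1/2}1_S,\qquad\mathsf J=\Phi^*\Gamma1_{A\setminus S}\Phi
\]
satisfy $\tr\mathsf J\ge c\nu$. Ward's identity gives $\|\Gamma^{1/2}G\Gamma^{1/2}\|\le1$, so $0\le\mathsf J\le1$.

The operator $\Phi$ is negligible near and outside $\partial\Lambda$. So, up to errors which are negligible in Hilbert--Schmidt norm,
\[
(H_\Lambda-E)\Phi=\Psi:=\Gamma^{1/2}1_S+U1_A\Phi,\qquad|\Psi|^2\le C\nu .
\]
Let $P$ project onto the intersection of $\ker\Pi\Phi$ with the spectral subspace $\Psi^*\Psi\le1/\varepsilon$. Its codimension is at most $C\varepsilon\nu$. Hence $\tr P\mathsf J\ge(c-C\varepsilon)\nu$.

For $f=Pf$ we have $\Phi f=\mathsf R\Psi f$. Since $\im U=\Gamma$ and $\mathsf R$ is self-adjoint,
\[
\langle f,\mathsf Jf\rangle=\im\langle\mathsf R\Psi f,1_{A\setminus S}\Psi f\rangle=\im\langle\mathsf R1_S\Psi f,1_{A\setminus S}\Psi f\rangle .
\]
Therefore, by \eqref{quiet},
\[
\tr P\mathsf J\le\|\Psi P\|\,|\Psi|\,|1_S\mathsf R1_{A\setminus S}|+o(1)\le C\varepsilon^{-1}\zeta^{1/2}\nu .
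\]
Choosing first $\varepsilon$ and then $\zeta$ small gives a contradiction.\qed

\section{Concluding remarks}\label{sec:concl}

(i) The exceptional set $I\setminus I_\lambda$ arises only from \eqref{res}. A Wegner estimate on $I$ with polynomial dependence on the volume, the interval length and $\lambda^{-1}$ would remove it. The Wegner estimate of \cite{KLNS} is confined to the bottom of the spectrum.

(ii) We have not shown that the spectrum in $I_\lambda$ is {\it purely} absolutely continuous. On the lattice purity comes from spectral averaging \cite{OA1}, for which we have no substitute in the RDM. Nor does Theorem~\ref{thm:special} assert that a single mobility edge separates the two regions.

(iii) Extended states at high energy and fixed coupling remain open. So does the spectral type near zero when the single-site Neumann ground state energy vanishes identically, the case left open in \cite{KLNS}. In both regimes scattering is weak for a reason other than the size of the potential, and a different initial medium would be needed.

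\end{document}
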